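\documentclass[twoside,reqno,12pt]{amsart}
\usepackage[left=1in,right=1in,top=1in,bottom=1in]{geometry}
\usepackage{amsfonts,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\inter}{\mathrm{int}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[An inverse spectral problem with sparse bands]
{Recovery of a Riemannian manifold from an arbitrarily small fraction of its spectral data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a compact Riemannian manifold is determined by the Dirichlet eigenvalues whose square roots lie in a sequence of bands, together with the Neumann traces of the corresponding eigenfunctions on any open part of the boundary. The bands have a fixed width and the gaps between them may have any fixed size, so an arbitrarily small fraction of the spectrum is used. The same holds for observations on an open subset of the interior. Nothing is assumed about the geodesic flow, and the norming constants are needed only up to polynomial factors. We also give explicit systems of arbitrarily narrow bands that determine every closed manifold. The proof has two parts. (1) On a small ball, functions with spectrum in the bands can be prescribed at will, up to finitely many linear conditions. (2) The data determine the distance from an observed point to the support of such a function. This lets us continue a local isometry along any path.
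\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

In this paper we prove that all but an arbitrarily small fraction of the data in Gel'fand's inverse spectral problem can be discarded. The problem \cite{Gelfand} asks one to find an elliptic operator from its eigenvalues and the boundary traces of its eigenfunctions. We study its geometric form, in which the unknown is a compact Riemannian manifold. We keep only the eigenpairs whose frequencies fall into a sequence of bands of fixed width, placed as far apart as we like, and we show that they determine the manifold up to isometry.

Liu, Quan, Saksala, and Yan \cite{LQSY} use the complete boundary spectral data to recover lower order terms on a known simple manifold, and they point to the principal part as the harder question. Here the principal part and the manifold itself are the unknowns, and geodesics may be trapped or have conjugate points. On the other hand, we treat only the Laplace--Beltrami operator, and our stability statement is qualitative.

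The usual first step is to convert the spectral data into the hyperbolic Dirichlet-to-Neumann map. This step is unavailable to us, since the data in the gaps cannot be filled in by analytic continuation in the frequency. We therefore work only with waves whose spectrum lies in the bands. The main point is that on a small ball these are almost as flexible as arbitrary waves.

\subsection{Problem setting and main results}

Throughout, $(M,g)$ is a smooth compact connected Riemannian manifold of dimension $n\ge2$ with smooth, possibly empty, boundary. We write $d$ for its distance function, $B(x,r)$ for its open balls, and $\nu$ for the outward unit normal. If $\p M=\emptyset$, we set $d(x,\p M)=\infty$. Let $\cP=\sqrt{-\Delta_g}$, with the Dirichlet boundary condition. The eigenvalues of $\cP$ are called \emph{frequencies}.

The \emph{observation set} $\Gamma$ is a nonempty open subset either of $\p M$ or of $M^\inter$. We put $\cO u=\p_\nu u|_\Gamma$ in the first case and $\cO u=u|_\Gamma$ in the second. Given $E\subset(0,\infty)$, let $\omega_1\le\omega_2\le\cdots$ be the frequencies that belong to $E$, repeated according to multiplicity. Let $\varphi_k$ be corresponding orthonormal eigenfunctions, and let $\psi_k=\cO\varphi_k$. The sequence $(\omega_k,\psi_k)$ is the \emph{spectral data in $E$}. The index $k$ counts only the frequencies in $E$.

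Now let $(M_1,g_1)$ and $(M_2,g_2)$ have observation sets of the same type, which are identified by a diffeomorphism and are both denoted by $\Gamma$. The metrics need not agree on $\Gamma$. We say that the manifolds have \emph{equivalent spectral data in $E$} if they have the same frequencies $\omega_k$ in $E$, with multiplicities, and the eigenfunctions can be chosen so that
\begin{equation}\label{eq:data}
\psi_{2,k}=c_k\psi_{1,k}\ \text{ on }\Gamma,
\qquad |c_k|+|c_k|^{-1}\le C(1+\omega_k)^N,
\end{equation}
for some numbers $c_k\neq0$ and constants $C,N$. The classical formulation is the case $E=(0,\infty)$ and $c_k=1$.

For $\ell>0$, we call $E$ an \emph{$\ell$-comb} if there is $L>0$ such that every subinterval of $(0,\infty)$ of length $L$ contains an open interval of length $\ell$ that lies in $E$. No bound is imposed on $L$. In particular, any bounded part of a comb may be deleted.

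The band width that we need depends on one geometric length. A \emph{generalized geodesic} is a unit speed billiard trajectory in the sense of Melrose and Sjöstrand, see Section~\ref{sec:waves}. We call $\rho>0$ \emph{admissible} for $M$ if the following conditions hold.
\begin{itemize}
\item[(A1)] A generalized geodesic with length in $(0,\rho]$ that begins and ends at the same point $x$ has length $2d(x,\p M)$.
\item[(A2)] The set $M^\rho=\{x:d(x,\p M)>\rho\}$ is nonempty, and geodesics of length at most $\rho$ that start in it are minimizing.
\end{itemize}
Every sufficiently small $\rho$ is admissible, by Lemma~\ref{lem:admissible}. If $M$ is closed, then its injectivity radius is admissible.

\subsection{Inverse spectral problem with sparse bands}

Our first main result is the following.

\begin{thm}\label{thm:comb}
There is an absolute constant $C_0$ with the following property. Let $\rho$ be admissible for $(M_1,g_1)$ and $(M_2,g_2)$, and let $E$ be an $\ell$-comb with $\ell\ge C_0/\rho$. If the two manifolds have equivalent spectral data in $E$, then there is a Riemannian isometry $\Phi\colon M_1\to M_2$ that is the identity on $\Gamma$.
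\end{thm}

The model case is $E=\bigcup_{j\ge1}(jP,jP+\ell)$, where $P$ is arbitrarily large. By the sharp Weyl law \cite{Seeley}, this set contains at most a proportion $C_M(1+\ell)/P$ of the frequencies. A single set can also serve for all manifolds. Indeed, for $\varepsilon>0$ the set
\[
\bigcup_{m\ge1}\bigcup_{j\ge1}(jP_m,\,jP_m+m),\qquad P_m=m2^m/\varepsilon,
\]
has upper density at most $\varepsilon$ and is an $\ell$-comb for every $\ell$.

Two examples show that the hypotheses cannot simply be dropped. First, a positive proportion of the eigenpairs is not enough by itself. The flat tori $\R^2/(2\Z\times2\Z)$ and $\R^2/(\Z\times4\Z)$ are not isometric. Both are double covers of $\R^2/(\Z\times2\Z)$, so half of their normalized eigenfunctions, with their eigenvalues, coincide on a small disk. We do not know whether every set of density greater than one half suffices.

Second, the order $1/\rho$ of the band width is optimal for general combs. The frequencies of the unit sphere $S^2$ are $\sqrt{j(j+1)}$. The set $\bigcup_{j=2,4,\dots}(j-\frac14,j+\frac54)$ is a $\frac32$-comb and contains only frequencies with $j$ even. In this set $S^2$ and $\R P^2$ have equivalent data on a small disk, with $c_k=\sqrt2$. Rescaling gives an example for every value of $\rho$.

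\subsection{Inverse spectral problem with arbitrarily narrow bands}

In the last example the bands resonate with the length of the closed geodesics. Our second main result shows that, on closed manifolds, the width of the bands is irrelevant once such resonances are ruled out. For $h,\varepsilon>0$, let
\begin{equation}\label{eq:universal}
E_{h,\varepsilon}=\bigcup\Big\{\big((j-1)h,(j+1)h\big):\ j\ge1,\ \dist(j^2\sqrt2,\Z)<\varepsilon\Big\}.
\end{equation}
The sequence $j^2\sqrt2$ is equidistributed modulo one, so this set has upper density at most $4\varepsilon$.

\begin{thm}\label{thm:universal}
Let $h,\varepsilon>0$. If two closed manifolds have equivalent spectral data in $E_{h,\varepsilon}$ on an open set $\Gamma$, then they are isometric, by an isometry that is the identity on $\Gamma$.
\end{thm}

Finally, compactness turns Theorem~\ref{thm:comb} into a statement about finite and noisy data. For $\chi\in C_c^\infty(0,\infty)$, set
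\[
K_g(\chi)(z,z')=\sum\chi(\omega_k)\psi_k(z)\overline{\psi_k(z')},\qquad z,z'\in\Gamma,
\]
where the sum runs over all frequencies in the support of $\chi$.

\begin{cor}\label{cor:compact}
Fix $M$ and $\Gamma$. Let $\mathcal K$ be a $C^\infty$-compact set of metrics on $M$ with a common admissible $\rho$, and let $\ell\ge C_0/\rho$.
\begin{itemize}
\item[(a)] For every open $\ell$-comb $E$ and every $\varepsilon>0$ there are $\delta>0$ and $\chi_1,\dots,\chi_J\in C_c^\infty(E)$ with the following property. If $g_1,g_2\in\mathcal K$ satisfy $|K_{g_1}(\chi_i)-K_{g_2}(\chi_i)|<\delta$ on $\Gamma\times\Gamma$ for all $i$, then the Gromov--Hausdorff distance between $(M,g_1)$ and $(M,g_2)$ is less than $\varepsilon$.
\item[(b)] There is a union $E_*$ of intervals of length $\ell$, with gaps tending to infinity, such that any two metrics in $\mathcal K$ with the same spectral data in $E_*$ are isometric.
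\end{itemize}
\end{cor}

\subsection{Previous literature}

With complete data, a potential on a Euclidean domain was recovered in \cite{NSU}. The geometric problem was solved by Belishev and Kurylev \cite{BK}, using the boundary control method \cite{Belishev} and the unique continuation theorem of Tataru \cite{Tataru}. We refer to \cite{KKL} for data on a part of the boundary and to \cite{HLOS} for interior data. Stability estimates on general manifolds are given in \cite{BKL,BILL}, and Hölder estimates for magnetic Schrödinger operators on simple manifolds in \cite{LQSY}.

Turning to incomplete data, on an interval the loss of a single eigenpair already destroys uniqueness for the potential \cite{PT}. Isozaki \cite{Isozaki} discovered that in higher dimensions finitely many eigenpairs may be omitted. His approach has been extended to asymptotically close data, to magnetic potentials on simple manifolds, and to Robin conditions, see \cite{CS,BCDKS,MM}. Feizmohammadi and Krupchyk \cite{FK} recover a potential on a closed manifold from a possibly sparse set of eigenpairs, under geometric conditions on the observation set. In all these works the metric is known. For an unknown metric, the closest result is that of Katchalov and Kurylev \cite{KK}, who allow finitely many eigenpairs to be missing. To our knowledge, Theorems~\ref{thm:comb} and~\ref{thm:universal} are the first to recover an arbitrary manifold when a positive proportion of the eigenpairs is missing.

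One might try to restore the missing data by harmonic analysis in the frequency variable. By finite speed of propagation, the difference of two sets of data gives measures whose Fourier transforms vanish near the origin. Beurling's gap theorem, see \cite{Koosis}, shows that such a measure is zero if it vanishes on disjoint intervals with centers $\mu_j$ and lengths $\ell_j$ such that $\sum\ell_j^2/\mu_j^2=\infty$. Nothing of this kind holds for bands of fixed width. For any $R$ and $P>\ell$, there is a nonzero discrete $P$-periodic measure that vanishes on $(0,\ell)$ and whose Fourier transform vanishes on $(-R,R)$, since this imposes only finitely many linear conditions.

Our proof borrows two ideas. Lassas and Oksanen \cite{LO} observed that the geometry can be recovered when the norms of waves are known only up to constants. Ylinen \cite{Ylinen} recently found the sharp spectral threshold in the related problem with disjoint sources and receivers. Our treatment of distance functions is in the spirit of \cite{LO} and of the boundary control method. Also, we bound a spectral projection from below with a band-limited minorant, as in the work of Ingham \cite{Ingham} and of Beurling and Selberg, see \cite{Vaaler}. The resulting inequality is a relative of the Logvinenko--Sereda theorem \cite{LS}.

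\subsection{Outline for the proof of the main results}

Let $\Pi_E$ be the orthogonal projection onto the span of the eigenfunctions with frequency in $E$. The first step is to show that $\|\Pi_Ef\|\ge c\|f\|$, modulo a compact error, when $f$ is supported in a small ball. The reason is that the wave generated by $f$ leaves the ball at once and rarely comes back. The spectral measure of $f$ is therefore spread evenly over the bands and the gaps. By duality, there is a function with spectrum in $E$ whose support, inside a ball of fixed radius, is concentrated near any given point.

In the second step we transfer this function to the other manifold by keeping its eigenfunction coefficients. Tataru's theorem shows that the transfer preserves the distance from each observed point to the support. This gives a one-sided comparison of distance functions, and exchanging the two manifolds gives equality. A local isometry can then be extended by a definite amount. Elliptic unique continuation carries the data into the new region, and the argument can be repeated.

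Section~\ref{sec:waves} collects the facts about waves that we use, and Section~\ref{sec:band} contains the first step. The second step and the proof of Theorem~\ref{thm:comb} are in Section~\ref{sec:proof1}. Theorem~\ref{thm:universal} and Corollary~\ref{cor:compact} are proved in Sections~\ref{sec:proof2} and~\ref{sec:proof3}.

\section{Wave Propagation}\label{sec:waves}

We write $\widehat m(t)=\int m(\omega)e^{-it\omega}\,d\omega$, and $1_V$ for multiplication by the characteristic function of $V$. Waves have finite speed: $\cos(t\cP)f$ is supported within distance $|t|$ of $\supp f$.

\subsection{Propagation of singularities}

A generalized geodesic is the projection to $M$ of a generalized bicharacteristic of $\p_t^2-\Delta_g$, parametrized by $t$. It is an ordinary geodesic in $M^\inter$, it reflects when it meets $\p M$ transversally, and it may glide along $\p M$. We use three facts from \cite{MS} and \cite[Sections 24.3 and 24.5]{Hormander}. For closed manifolds only the usual propagation of singularities is needed.
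\begin{itemize}
\item[(G1)] In boundary normal coordinates $(x',x_n)$, in which $g=dx_n^2+h_{ab}\,dx^adx^b$, the tangential variables are continuous along a generalized geodesic and satisfy
\[
\dot x^a=h^{ab}\xi_b,\qquad \dot\xi_a=-\tfrac12(\p_ah^{bc})\xi_b\xi_c .
\]
\item[(G2)] Every sequence of generalized geodesics of bounded length has a subsequence that converges uniformly to a generalized geodesic.
\item[(G3)] If $f\in L^2(M)$ and no generalized geodesic of length $|t_0|$ joins $\supp f$ to $x_0$, then $\cos(t\cP)f$ is smooth, up to the boundary, near $(t_0,x_0)$.
\end{itemize}

\begin{lem}\label{lem:admissible}
Every sufficiently small $\rho>0$ is admissible for $M$.
\end{lem}

\begin{proof}
Embed $M$ isometrically in a closed manifold of the same dimension. If $\rho$ is smaller than the injectivity radius of that manifold and smaller than $\max_xd(x,\p M)$, then (A2) holds, and so does (A1) for $x\in M^\rho$.

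If $d(x,\p M)\le\rho$ and $\rho$ is small, then a generalized geodesic of length at most $\rho$ from $x$ stays in one of finitely many boundary normal charts. By (G1) we have $|\xi'(t)-\xi'(0)|\le Ct|\xi'(0)|$. Hence
\[
x^a(t)-x^a(0)=t\,h^{ab}(x)\xi_b(0)+O(t^2|\xi'(0)|).
\]
For small $\rho$, a return to $x$ at a time $t\in(0,\rho]$ therefore forces $\xi'=0$. The curve then runs along the normal through $x$, and it can return only at the time $2d(x,\p M)$.
\end{proof}

For a finite nonempty set $Y\subset M$ and $T>0$, let $\cL_T(Y)\subset[0,T]$ be the set of lengths, not exceeding $T$, of generalized geodesics with both endpoints in $Y$. It contains $0$.

\begin{lem}\label{lem:compact}
For every $\eta>0$, the set $Y$ has an open neighborhood $V$ with the following property. If $m$ is a bounded even continuous function and $\widehat m$ is supported in
\[
I=\{t\in[-T,T]:\dist(|t|,\cL_T(Y))\ge\eta\},
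\]
then $1_Vm(\cP)1_V$ is compact on $L^2(M)$.
\end{lem}

\begin{proof}
By (G2), there is an open neighborhood $V'$ of $Y$ such that no generalized geodesic with both endpoints in $V'$ has length in $I$. Choose an open set $V\supset Y$ and a smooth function $\chi$, with compact support in $V'$, that equals one on $\overline V$.

Let $f\in L^2(V)$. By (G3), the function $\chi\cos(t\cP)f$ is smooth near $I\times M$. Since $\widehat m$ is a distribution supported in the compact set $I$, the function
\[
\chi\, m(\cP)f=\frac1{2\pi}\big\langle\widehat m(t),\chi\cos(t\cP)f\big\rangle
\]
is smooth on $M$. By the closed graph theorem, $\chi\,m(\cP)1_V$ is bounded from $L^2(M)$ to $H^1(M)$. Thus it is compact on $L^2(M)$.
\end{proof}

\subsection{Unique continuation}

We use Tataru's theorem \cite{Tataru} in the following form, see \cite[Theorem 3.16]{KKL}. Let $v$ be a smooth solution of the wave equation on $(-r,r)\times M$, and let $\Gamma'\subset\p M$ be open and nonempty. If the Cauchy data of $v$ vanish on $(-r,r)\times\Gamma'$, then $v(0,x)=0$ whenever $d(x,\Gamma')<r$. The same conclusion holds if $\Gamma'\subset M^\inter$ is open and $v=0$ on $(-r,r)\times\Gamma'$, as one sees by removing a small ball from $\Gamma'$.

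Let $u$ lie in the domain of every power of $\cP$, and let $z\in\Gamma$. Tataru's theorem and finite speed of propagation together give
\begin{equation}\label{eq:tataru}
d(z,\supp u)=\sup\big\{r\ge0:\ \cO\cos(t\cP)u\text{ vanishes near }(-r,r)\times\{z\}\text{ in }\R\times\Gamma\big\}.
\end{equation}

\section{Band-Limited Functions with Prescribed Local Support}\label{sec:band}

We say that $E$ \emph{resolves} a finite set $Y\subset M$ if $Y$ has an open neighborhood $V$ such that $1_V\Pi_E1_V$ is a Fredholm operator on $L^2(V)$. In this section we show that combs resolve points, and we derive two consequences.

\subsection{A lower bound for the spectral projection}

\begin{lem}\label{lem:criterion}
Let $m$ be a bounded even real function with $m\le0$ on $[0,\infty)\setminus E$. Suppose that $m=a+m_1+m_2$, where $a>0$ is a constant, $|m_1|\le a/2$, and $m_2$ is real and satisfies the hypotheses of Lemma~\ref{lem:compact} for some $T$ and $\eta$. Then $E$ resolves $Y$.
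\end{lem}

\begin{proof}
Take $V$ from Lemma~\ref{lem:compact}. On $[0,\infty)$ we have $m\le\|m\|_\infty1_E$. Thus, as operators on $L^2(V)$,
\[
\|m\|_\infty1_V\Pi_E1_V\ \ge\ 1_Vm(\cP)1_V\ \ge\ \frac a2+1_Vm_2(\cP)1_V.
\]
The last term is compact. Hence the essential spectrum of the self-adjoint operator $1_V\Pi_E1_V$ lies in $(0,\infty)$.
\end{proof}

We shall build $m$ from translates of the following function. The zero of its Fourier transform at $s$ serves to suppress one echo, for example the echo from a nearby boundary.

\begin{lem}\label{lem:minorant}
There is an absolute constant $C_0$ such that, whenever $0<s\le T$, there is an even real function $b$ with $|b|+|b'|=O((1+|\omega|)^{-4})$ and
\[
\supp\widehat b\subset[-T,T],\qquad \widehat b(0)>0,\qquad \widehat b(\pm s)=0,\qquad
b(\omega)\le0\ \text{ for }|\omega|\ge\frac{C_0}{2T}.
\]
\end{lem}

\begin{proof}
By scaling we may assume that $T=1$. Let $p_0\ge0$ be a nonzero even Schwartz function with $\supp\widehat p_0\subset[-1,1]$, and let $p=p_0*(1+\omega^2)^{-2}$. Then $\supp\widehat p\subset[-1,1]$, the function $p$ is bounded above and below by positive multiples of $(1+|\omega|)^{-4}$, and $|p'|\le Cp$. Fix an even real function $\chi\in C_c^\infty(-1,1)$ that equals one on $[-\frac12,\frac12]$. Fix also $\epsilon>0$ with $\epsilon\int\omega^2p\,d\omega\le1$.

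For $0<s\le\frac12$, define $b_s$ by
\[
\widehat b_s(t)=\chi(t)\big(s^2-t^2+\epsilon\widehat p(s)\big)-\epsilon\widehat p(t).
\]
Then $\widehat b_s(\pm s)=0$, and
\[
\widehat b_s(0)=s^2-\epsilon\int(1-\cos s\omega)\,p(\omega)\,d\omega\ge\frac{s^2}2 .
\]
The functions $b_s+\epsilon p$ form a bounded set in the Schwartz space. Therefore $b_s(\omega)\le0$ for $|\omega|\ge R$, where $R$ is independent of $s$.

For $\frac12<s\le1$ we take $b(\omega)=b_{1/2}(\omega/2)$, whose Fourier transform is supported in $[-\frac12,\frac12]$. The lemma follows with $C_0=4R$.
\end{proof}

\begin{prop}\label{prop:comb}
Let $\rho$ be admissible for $M$, and let $E$ be an $\ell$-comb with $\ell\ge C_0/\rho$. Then $E$ resolves every point of $M$ and every pair of points of $M^\rho$.
\end{prop}

\begin{proof}
Let $Y$ be such a point or pair. By (A1) and (A2), there is $s\in(0,\rho]$ with $\cL_\rho(Y)\subset\{0,s\}$. Let $b$ be given by Lemma~\ref{lem:minorant} with $T=\rho$.

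Since $E$ is a comb, we can choose $0=\mu_0<\mu_1<\cdots$, tending to infinity, so that the differences $w_j=\mu_j-\mu_{j-1}$ are bounded and $(\mu_j-\ell/2,\mu_j+\ell/2)\subset E$ for $j\ge1$. Put
\[
\sigma=\sum_{j\ge1}w_j(\delta_{\mu_j}+\delta_{-\mu_j}),\qquad m=\sigma*b .
\]
If $\omega\ge0$ and $\omega\notin E$, then $|\omega\pm\mu_j|\ge\ell/2$ for every $j\ge1$, and so $m(\omega)\le0$.

Let $G$ be the odd function that equals $\sigma([0,\omega])-\omega$ for $\omega\ge0$. Then $|G|\le\sup_jw_j$ and $\sigma=1+G'$. Consequently
\[
m=a+G*b',\qquad a=\widehat b(0)>0 .
\]
The Fourier transform $it\,\widehat b(t)$ of $b'$ is of class $C^1$ and vanishes at $0$ and at $\pm s$.

For small $\eta>0$, choose an even real cutoff $\theta_\eta$ with $|\theta_\eta|\le1$ and $|\theta_\eta'|\le C/\eta$, which equals one within distance $2\eta$ of $\{0,\pm s\}$ and is supported within distance $3\eta$ of this set. Write $b'=k_1+k_2$, where $\widehat k_1=\theta_\eta\widehat{b'}$. The function $\widehat k_1$ is $O(\eta)$, its derivative is $O(1)$, and its support has measure $O(\eta)$. Hence
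\[
\|k_1\|_{L^1}\le C\|\widehat k_1\|_{L^2}^{1/2}\|\p_t\widehat k_1\|_{L^2}^{1/2}\le C\eta .
\]
Let $m_1=G*k_1$ and $m_2=G*k_2$. Both are bounded, real, and even. If $\eta$ is small, then $|m_1|\le a/2$. The support of $\widehat m_2$ lies in $[-\rho,\rho]$ and at distance at least $\eta$ from $\{0,\pm s\}$. Lemma~\ref{lem:criterion} now applies.
\end{proof}

Only the choice of $\eta$, and with it the size of the neighborhood of $Y$, depends on the gaps of $E$. This is why the gaps may be arbitrarily long.

\subsection{Interpolation and separation of points}

Let $\cD_E$ be the space of sums $\sum a_k\varphi_k$, over the frequencies in $E$, whose coefficients decay faster than every power of $\omega_k$. These are the functions in the range of $\Pi_E$ that lie in the domain of every power of $\cP$.

\begin{lem}\label{lem:interpolation}
Suppose that $E$ resolves every point of $M$. Then there is $r_0>0$ such that, for every $x\in M$ and every $\epsilon\in(0,r_0)$, some $u\in\cD_E$ satisfies
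\[
\emptyset\neq\supp u\cap B(x,r_0)\subset B(x,\epsilon).
\]
\end{lem}

\begin{proof}
By compactness, there is $r_0>0$ such that each ball $B(x,2r_0)$ lies in an open set $V$ for which $1_V\Pi_E1_V$ is Fredholm. The range of this operator has finite codimension in $L^2(V)$. It therefore contains a function $f\ne0$ that vanishes outside $B(x,\epsilon/2)$. In other words, some $u_0$ in the range of $\Pi_E$ equals $f$ on $V$.

Let $\kappa\in C_c^\infty(-\epsilon/2,\epsilon/2)$ be even and nonnegative, with integral one, and put
\[
u=\int\kappa(t)\cos(t\cP)u_0\,dt=\widehat\kappa(\cP)u_0\in\cD_E .
\]
By finite speed of propagation, $\supp u\cap B(x,r_0)\subset B(x,\epsilon)$. As the support of $\kappa$ shrinks, $u$ tends to $u_0$ in $L^2(M)$. Thus we can arrange that $u$ does not vanish identically on $B(x,\epsilon)$.
\end{proof}

\begin{lem}\label{lem:separation}
Let $x,x'\in M^\inter$ be distinct. If $E$ resolves $\{x\}$, then $\varphi_k(x)\ne0$ for some $\omega_k\in E$. If $E$ resolves $\{x,x'\}$, then $\varphi_k(x)\neq\varphi_k(x')$ for some $\omega_k\in E$.
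\end{lem}

\begin{proof}
Let $f=\delta_x$ in the first case and $f=\delta_x-\delta_{x'}$ in the second. Suppose that $f$ annihilates every $\varphi_k$ with $\omega_k\in E$. Let $V$ be a neighborhood of $\supp f$ for which $1_V\Pi_E1_V$ is Fredholm. For small $\epsilon>0$, consider
\[
X=\{\widehat\kappa(\cP)f:\ \kappa\in C_c^\infty(-\epsilon,\epsilon)\text{ is even}\}.
\]
The elements of $X$ are smooth, are supported within distance $\epsilon$ of $\supp f$, and are annihilated by $\Pi_E$. Thus $X$ lies in the kernel of $1_V\Pi_E1_V$, and it is finite-dimensional.

The space $X$ is nonzero, since its elements approximate $f$. It is invariant under $\Delta_g$, since $\Delta_g\widehat\kappa(\cP)f=\widehat{\kappa''}(\cP)f$. Hence $X$ contains an eigenfunction of $\Delta_g$. This eigenfunction vanishes on a nonempty open set, which contradicts elliptic unique continuation.
\end{proof}

\section{Proof of Theorem \ref{thm:comb}}\label{sec:proof1}

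By Proposition~\ref{prop:comb}, Theorem~\ref{thm:comb} follows from the next statement, which makes no reference to combs.

\begin{prop}\label{prop:main}
Let $M_1$ and $M_2$ have equivalent spectral data in a set $E$, and let $\rho>0$. Suppose that, for $j=1,2$, the set $M_j^\rho$ is nonempty, and $E$ resolves every point of $M_j$ and every pair of points of $M_j^\rho$. Then there is an isometry $\Phi\colon M_1\to M_2$ that is the identity on $\Gamma$.
\end{prop}

We assume these hypotheses for the rest of the section, and we use the subscript $j$ for objects on $M_j$. With $c_k$ as in \eqref{eq:data}, put $e_{1,k}=\varphi_{1,k}$ and $e_{2,k}=c_k^{-1}\varphi_{2,k}$. Then $\cO e_{1,k}=\cO e_{2,k}$ for all $k$. The formula
\[
U\sum a_ke_{1,k}=\sum a_ke_{2,k}
\]
defines a bijection $U\colon\cD_{E,1}\to\cD_{E,2}$, by the polynomial bounds in \eqref{eq:data}.

A \emph{match} is an isometry $\Phi$ from an open set $Z\subset M_1^\inter$ onto an open subset of $M_2^\inter$ such that $e_{2,k}\circ\Phi=e_{1,k}$ on $Z$ for all $k$. These notions are symmetric in the two manifolds, and so are the arguments below. We fix $r_1>0$ such that Lemma~\ref{lem:interpolation} holds on both manifolds with $r_0=3r_1$.

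\subsection{Comparison of distance functions}

In this subsection, $\Phi$ is either a match defined on $Z$, or the identity map of $Z=\Gamma$. In both cases the waves $\cos(t\cP_1)u$ and $\cos(t\cP_2)Uu$ produce the same observations on $\R\times Z$, under the identification $\Phi$. Applying \eqref{eq:tataru} on each manifold, we obtain
\begin{equation}\label{eq:supports}
d_1(z,\supp u)=d_2(\Phi(z),\supp Uu),\qquad z\in Z,\quad u\in\cD_{E,1}.
\end{equation}

\begin{lem}\label{lem:touch}
Let $z_0\in Z$ and $x\in M_1$ satisfy $d_1(z_0,x)<r_1$. Then there is $y\in M_2$ such that
\[
d_2(\Phi(z),y)\ge d_1(z,x)\qquad\text{for all }z\in Z\cap B_1(x,r_1),
\]
with equality at $z=z_0$.
\end{lem}

\begin{proof}
For $0<\epsilon<r_1$, let $u_\epsilon$ be the function given by Lemma~\ref{lem:interpolation} at $x$. Let $z\in Z\cap B_1(x,r_1)$. The part of $\supp u_\epsilon$ outside $B_1(x,3r_1)$ is at distance more than $2r_1$ from $z$, and the remaining part is nonempty and lies in $B_1(x,\epsilon)$. By \eqref{eq:supports},
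\begin{equation}\label{eq:approx}
\big|d_2(\Phi(z),\supp Uu_\epsilon)-d_1(z,x)\big|\le\epsilon .
\end{equation}
Let $y_\epsilon$ be a point of $\supp Uu_\epsilon$ nearest to $\Phi(z_0)$. Any limit point $y$ of $y_\epsilon$, as $\epsilon\to0$, has the stated properties.
\end{proof}

\subsection{Construction of local isometries}

We first show that a match can be extended by a definite amount.

\begin{lem}\label{lem:extend}
Let $K_j\subset M_j^\inter$ be compact. There is $r>0$ with the following property. If $\Phi$ is a match defined near $z_0\in K_1$ and $\Phi(z_0)\in K_2$, then the germ of $\Phi$ at $z_0$ extends to a match on $B_1(z_0,r)$.
\end{lem}

\begin{proof}
Choose $r\le r_1$ so small that the balls of radius $3r$ centered in $K_j$ lie in $M_j^\inter$ and are strongly convex normal neighborhoods. On $B_1(z_0,r)$, define the diffeomorphism
\[
\Psi=\exp_{\Phi(z_0)}\circ\, d\Phi_{z_0}\circ\exp_{z_0}^{-1}.
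\]
It agrees with $\Phi$ near $z_0$, since $\Phi$ is an isometry.

Let $x\in B_1(z_0,r)\setminus\{z_0\}$, and take $y$ from Lemma~\ref{lem:touch}. The functions $d_2(\Phi(\cdot),y)$ and $d_1(\cdot,x)$ are smooth near $z_0$, and their difference has a local minimum, equal to zero, at $z_0$. Thus they have the same value and the same differential at $z_0$. These determine the length and the initial direction of the geodesics to $y$ and to $x$, and so $y=\Psi(x)$.

Now exchange the manifolds and start from the point $\Psi(x)$. The same argument produces the point $\Psi^{-1}(\Psi(x))=x$, together with the opposite inequality. We conclude that
\begin{equation}\label{eq:equal}
d_2(\Phi(z),\Psi(x))=d_1(z,x)
\end{equation}
whenever $z\in Z$ and both sides are less than $r_1$.

For $z$ near $z_0$, we differentiate \eqref{eq:equal} with respect to $x$. The differential of the right-hand side is a unit covector for $g_1$, and that of the left-hand side is a unit covector for $\Psi^*g_2$. As $z$ varies, these covectors fill an open subset of the unit cosphere at $x$. Two quadratic forms that agree on an open cone are equal. Hence $\Psi^*g_2=g_1$ at $x$, and by continuity also at $z_0$.

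Finally, the function $e_{2,k}\circ\Psi-e_{1,k}$ solves $(\Delta_{g_1}+\omega_k^2)v=0$ in $B_1(z_0,r)$ and vanishes near $z_0$. By elliptic unique continuation it vanishes identically.
\end{proof}

The next lemma provides the first match.

\begin{lem}\label{lem:start}
Every point of $\Gamma$ has a neighborhood in $M_1$ on which there is a smooth map into $M_2$ that is the identity on $\Gamma$ and whose restriction to $M_1^\inter$ is a match.
\end{lem}

\begin{proof}
Suppose first that $\Gamma$ lies in the interior. Let $x\in\Gamma$, and let $u_\epsilon$ be as in the proof of Lemma~\ref{lem:touch}. Since $Uu_\epsilon=u_\epsilon$ on $\Gamma$, the support of $Uu_\epsilon$ contains points that tend to $x$. Hence \eqref{eq:approx} gives $d_1(z,x)\le d_2(z,x)$ for $z$ near $x$. By symmetry, equality holds. Thus $g_1=g_2$ on $\Gamma$, and the identity map of $\Gamma$ is a match.

Suppose next that $\Gamma$ lies in the boundary. Let $\Gamma'$ be a connected open set whose closure is a compact subset of $\Gamma$. Choose $s_0<r_1/2$ so small that the following hold for $j=1,2$.
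\begin{itemize}
\item Boundary normal coordinates $(z,s)$ are valid in the collar $\{s<3s_0\}$ of $M_j$, and $3s_0$ is less than the injectivity radius of a closed extension of $M_j$.
\item If $z_0\in\Gamma'$, then every point of $\p M_j$ within $d_j$-distance $2s_0$ of $z_0$ belongs to $\Gamma$ and is within distance $r_1/2$ of $z_0$ in both manifolds.
\end{itemize}
Let $\Psi$ be the map that is the identity in boundary normal coordinates on $\Gamma'\times[0,s_0)$.

Let $x=(z_0,s)$, where $z_0\in\Gamma'$ and $0<s<s_0$, and take $y$ from Lemma~\ref{lem:touch}. Then $d_2(z_0,y)=s$. A boundary point $z$ nearest to $y$ is within $d_2$-distance $2s$ of $z_0$, so it belongs to $\Gamma\cap B_1(x,r_1)$. Therefore
\[
d_2(z,y)\ge d_1(z,x)\ge s .
\]
It follows that $z_0$ is itself a boundary point nearest to $y$, and so $y=\Psi(x)$. Exchanging the manifolds, we get $d_2(z,\Psi(x))=d_1(z,x)$ whenever $z\in\Gamma$ and both sides are less than $r_1$.

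The geodesics that leave $x$ in directions close to the direction of $z_0$ meet $\Gamma$ transversally and minimize up to that point. The same is true at $\Psi(x)$. Hence both distance functions are smooth near $(z_0,x)$, and their differentials at $x$ fill an open subset of the unit cosphere as $z$ varies in $\Gamma$. As in Lemma~\ref{lem:extend}, this implies that $\Psi^*g_2=g_1$.

The function $e_{2,k}\circ\Psi-e_{1,k}$ now solves $(\Delta_{g_1}+\omega_k^2)v=0$ and has zero Cauchy data on $\Gamma'$. Thus it vanishes identically.
\end{proof}

\subsection{The global isometry}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
For $x\in M_j$, let $\iota_j(x)=(e_{j,k}(x))_k$. A match satisfies $\iota_2\circ\Phi=\iota_1$. By Lemma~\ref{lem:separation} and the Dirichlet condition,
\begin{equation}\label{eq:iota}
\iota_j(x)=0\iff x\in\p M_j,\qquad\text{and}\qquad \iota_j\text{ is injective on }M_j^\rho .
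\end{equation}

\emph{Step 1: the germ of a match can be continued along every smooth path $\gamma\colon[0,1]\to M_1^\inter$.} Suppose that it has been continued for $t<t_*$, and let $\gamma_2(t)$ be the image of $\gamma(t)$. The two paths have the same speed, so $\gamma_2(t)$ has a limit $y_*\in M_2$ as $t\to t_*$. By continuity,
\[
\iota_2(y_*)=\iota_1(\gamma(t_*))\ne0 .
\]
Hence $y_*\in M_2^\inter$. Both paths therefore stay in compact subsets of the interiors, and Lemma~\ref{lem:extend} continues the germ to $t_*$ and beyond. The continuation is unique, because a local isometry is determined by its value and its differential at one point. Together with Lemma~\ref{lem:start}, this shows that there is a germ of a match at every point of $M_1^\inter$.

\emph{Step 2: matches preserve the distance to the boundary.} Suppose that $d_1(x,\p M_1)<d_2(\Phi(x),\p M_2)$. Continue the germ along a shortest geodesic from $x$ toward $\p M_1$. The image path is too short to reach $\p M_2$, so it converges to an interior point. At this point $\iota_2$ vanishes, contrary to \eqref{eq:iota}. The opposite inequality is excluded by symmetry.

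\emph{Step 3: there is only one germ of a match at each point.} By Step 2, a germ at a point of $M_1^\rho$ takes values in $M_2^\rho$. There $\iota_2$ is injective, so the germ is determined by the equation $\iota_2\circ\Phi=\iota_1$. Two germs at any other point can be continued along a path into $M_1^\rho$. They agree at the end of this path, and hence along all of it.

The germs thus fit together into a local isometry $\Phi\colon M_1^\inter\to M_2^\inter$. Exchanging the manifolds gives its inverse. Since $\Phi$ preserves the distance to the boundary, in boundary normal coordinates it has the form $(z,s)\mapsto(\phi(z),s)$ with a diffeomorphism $\phi$. It therefore extends to a smooth isometry $M_1\to M_2$. Near $\Gamma$ it coincides with the maps in Lemma~\ref{lem:start}, by Step 3, so it is the identity on $\Gamma$.
\end{proof}

The proof of Theorem~\ref{thm:comb} is complete. We note that the last step in each of Lemmas~\ref{lem:extend} and~\ref{lem:start} uses that the operator is determined by the metric. This is why the argument does not cover unknown lower order terms.

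\section{Proof of Theorem \ref{thm:universal}}\label{sec:proof2}

By Proposition~\ref{prop:main}, it suffices to prove that $E=E_{h,\varepsilon}$ resolves every finite subset $Y$ of every closed manifold $M$. Narrow bands force us to follow the waves for a long time, so there are now many echoes. We show that they occupy few time intervals and that each of these intervals contributes little.

\begin{lem}\label{lem:lengths}
For every $T>0$, the set $\cL_T(Y)$ can be covered by $O(\eta^{-1/4})$ intervals of length $\eta$, as $\eta\to0$.
\end{lem}

\begin{proof}
Let $x_0,x_N\in Y$, where $N$ is an integer such that $2T/N$ is less than the injectivity radius. The function
\[
(x_1,\dots,x_{N-1})\longmapsto N\sum_{i=0}^{N-1}d(x_i,x_{i+1})^2
\]
is smooth near the compact set on which $d(x_i,x_{i+1})\le T/N$ for all $i$. A geodesic of length $s\le T$ from $x_0$ to $x_N$, divided into $N$ equal parts, gives a critical point in this compact set, with critical value $s^2$.

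By Yomdin's quantitative Sard theorem \cite{Yomdin}, the critical values that a $C^k$ function of $D$ variables takes on a compact set can be covered by $O(\eta^{-D/k})$ intervals of length $\eta$. We apply this with $k\ge4D$. The nonzero elements of $\cL_T(Y)$ are bounded away from zero, so taking square roots does not affect the estimate.
\end{proof}

Let $\beta\ge0$ be a smooth function on $\R/\Z$ with mean one that vanishes where $\dist(\cdot,\Z)\ge\varepsilon$. Define an even function $W\ge0$ by
\[
W(\omega)=\beta(j^2\sqrt2)\quad\text{if }|\omega-jh|<h/2,\quad j\in\Z\setminus\{0\},
\]
and by $W=0$ elsewhere.

\begin{lem}\label{lem:weyl}
There is $C>0$ such that, for every bounded interval $I$ and every $t\in\R$,
\[
\Big|\int_I(W(\omega)-1)e^{-it\omega}\,d\omega\Big|\le C(1+|I|)^{2/3}.
\]
\end{lem}

\begin{proof}
Let $J$ be a set of $N$ consecutive integers, let $l\neq0$ be an integer, and let $\vartheta\in\R$. Weyl's differencing argument gives
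\[
\Big|\sum_{j\in J}e^{2\pi i(l\sqrt2j^2+\vartheta j)}\Big|^2\le N+\sum_{r=1}^{N-1}\dist(2l\sqrt2\,r,\Z)^{-1}.
\]
We have $\dist(k\sqrt2,\Z)\ge1/(4|k|)$ for all integers $k\neq0$. Hence the points $2l\sqrt2\,r$, $0\le r<N$, are $1/(8|l|N)$-separated modulo one, and the right-hand side is at most $C|l|N\log(2N)$. Expanding $\beta-1$ in its rapidly convergent Fourier series, we obtain
\[
\Big|\sum_{j\in J}\big(\beta(j^2\sqrt2)-1\big)e^{2\pi i\vartheta j}\Big|\le CN^{2/3},
\]
uniformly in $J$ and $\vartheta$. Up to a bounded error, the integral in the lemma equals such a sum, with $N\le|I|/h$, multiplied by a factor of modulus at most $h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Let $b$ be given by Lemma~\ref{lem:minorant} with $s=T=C_0/h$, so that $b(\omega)\le0$ for $|\omega|\ge h/2$. Put $m=W*b$. By \eqref{eq:universal}, every point of $[0,\infty)\setminus E$ is at distance at least $h/2$ from $\supp W$. Hence $m\le0$ on $[0,\infty)\setminus E$. Moreover,
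\[
m=a+(W-1)*b,\qquad a=\widehat b(0)>0 .
\]

Choose an even real function $\theta\in C_c^\infty(-1,1)$ with $\sum_{j\in\Z}\theta(t-j)=1$. For small $\eta>0$, let $k_j$ be the function with $\widehat k_j(t)=\theta(t/\eta-j)$. Then $k_j(\omega)=\eta\,e^{ij\eta\omega}\check\theta(\eta\omega)$, where $\check\theta$ is the inverse Fourier transform of $\theta$. An integration by parts and Lemma~\ref{lem:weyl} give
\[
\|(W-1)*k_j\|_\infty\le C\int\eta^2|\check\theta'(\eta\omega)|(1+|\omega|)^{2/3}\,d\omega\le C\eta^{1/3},
\]
uniformly in $j$.

Let $k$ be the sum of those $k_j$ for which $\dist(|j|\eta,\cL_T(Y))\le3\eta$. By Lemma~\ref{lem:lengths}, this sum has $O(\eta^{-1/4})$ terms. The function $\widehat k$ is even and real, and it equals one within distance $2\eta$ of $\pm\cL_T(Y)$. We set
\[
m_1=(W-1)*k*b,\qquad m_2=(W-1)*(b-k*b).
\]
Then $m=a+m_1+m_2$, and
\[
\|m_1\|_\infty\le C\eta^{1/3-1/4}\le a/2
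\]
if $\eta$ is small. The function $m_2$ is bounded, real, and even. Its Fourier transform is supported in $[-T,T]$ and at distance at least $\eta$ from $\pm\cL_T(Y)$. By Lemma~\ref{lem:criterion}, the set $E$ resolves $Y$. The theorem now follows from Proposition~\ref{prop:main}, since $M_j^\rho=M_j$ for closed manifolds.
\end{proof}

\section{Proof of Corollary \ref{cor:compact}}\label{sec:proof3}

Suppose that $K_{g_1}(\chi)=K_{g_2}(\chi)$ for all $\chi\in C_c^\infty(E)$. Then, for each $\omega\in E$, the kernel $\sum_{\omega_k=\omega}\psi_k(z)\overline{\psi_k(z')}$ is the same for both metrics. The functions $\psi_k$ in this sum are linearly independent, by elliptic unique continuation. Hence the two multiplicities of $\omega$ agree, and the traces agree after a unitary change of basis in the eigenspace. By Theorem~\ref{thm:comb}, the metrics are isometric.

The pairs $(g_1,g_2)\in\mathcal K^2$ at Gromov--Hausdorff distance at least $\varepsilon$ form a compact set. We have just seen that each of them is distinguished by some $\chi\in C_c^\infty(E)$. For fixed $\chi$, the kernel $K_g(\chi)$ depends continuously on $g$ in the uniform norm, by standard perturbation theory and elliptic regularity. Thus the same $\chi$ distinguishes all nearby pairs by a definite amount. Passing to a finite subcover proves (a).

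To prove (b), we construct $E_*$ in stages. At stage $i$, we take a comb made of open intervals of length $\ell$, separated by gaps of length $i$, which begins at distance at least $i$ beyond the intervals already chosen. We apply (a) to this comb with $\varepsilon=1/i$, and we add to $E_*$ the finitely many intervals that meet the supports of the resulting test functions. Two metrics in $\mathcal K$ with the same data in $E_*$ are then at Gromov--Hausdorff distance less than $1/i$ for every $i$, so they are isometric. \qed

\end{document}
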